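\documentclass[10pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,geometry,enumitem,hyperref}
\numberwithin{equation}{section}
\newtheorem{theo}{Theorem}
\newtheorem{hypothesis}{Hypothesis}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{corollary}[proposition]{Corollary}
\newtheorem{lemma}[proposition]{Lemma}
\theoremstyle{definition}
\newtheorem{defi}[proposition]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[proposition]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\Sp}{\mathbb S}
\newcommand{\cC}{\mathcal C}
\newcommand{\cH}{\mathcal H}
\newcommand{\cL}{\mathcal L}
\newcommand{\sG}{\mathsf G}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\ext}{ext}
\DeclareMathOperator{\conv}{conv}

\begin{document}

\title[Martin boundary in arbitrary planar media]{On the Martin boundary structure of planar diffusions and random walks in arbitrary media}
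\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider a transient diffusion in a plane domain, with measurable, locally elliptic coefficients that are smooth near one point $o$. We assume no translation invariance, no reversibility and no condition at infinity, and we classify the possible Martin boundaries.
(i) The logarithmic gradient of the Green's function at $o$ maps the domain homeomorphically onto the complement of a family of disjoint compact convex sets, one for each end. It maps the Martin boundary onto the boundaries of these sets.
(ii) The minimal points are the extreme points, and every non-minimal Martin function is a convex combination of exactly two minimal ones. In a simply connected domain, the Martin boundary is therefore a point, a segment or a circle.
(iii) Conversely, every compact convex set containing the origin is produced by a smooth diffusion in the plane.

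As an application, the Martin boundary is a circle in stationary ergodic planar media whose Green's function satisfies an exponential decay condition. By a different argument, we obtain a discrete version of the structure theorem for Markov chains with bounded, possibly crossing, jumps on planar graphs.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction and main results}

\subsection{Context, goals and strategy}

The Martin boundary of a transient process records all the limits of quotients of Green's functions. Its minimal part parametrises the positive harmonic functions. For a homogeneous random walk with drift in $\Z^2$, Ney and Spitzer \cite{NS} showed that both are a circle. Inhomogeneous planar processes have mostly been studied one model at a time, through asymptotics of the Green's function. See \cite{KM,IL,IKR} for random walks in the quadrant, the survey \cite{Fr} for reflected Brownian motion, and \cite{Mu,MT} for elliptic operators with a product structure.

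In some of these models the full boundary is larger than the minimal one. The reflected walks of Ignatiouk-Robert, Kourkova and Raschel \cite{IKR} have two minimal points, and their full boundary may be countable or uncountable. Franceschi, Kourkova and Petit \cite{FKP} recently solved a diffusion model with constant coefficients in each of two half-planes. Its Martin boundary is a circle made of two arcs of minimal points joined by two segments of non-minimal points. They point out that few examples of non-minimality are known, and that media made of several cones have received little attention. This raises a general question: \emph{what can the Martin boundary of a planar medium be, and what are its non-minimal points?}

Few results apply without a special structure. The closest one is the theorem of Nadirashvili \cite{Na} that, for the Laplacian, the Martin compactification of a plane domain is homeomorphic to a subset of the sphere. When the complement of the domain lies in a line, at most two minimal points lie over each boundary point \cite{An,Be}. In the discrete setting, the Martin boundary of simple random walk on a transient bounded degree triangulation of the plane is a circle \cite{ABGN,HP}. For more general planar graphs and chains, the Poisson boundary is identified in \cite{Ge,HP}.

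\medskip
We give a complete answer to the question for diffusions in the plane. The main results are the following.
\begin{enumerate}[label=(\roman*)]
\item The Martin boundary is the boundary of a compact convex set, through an explicit homeomorphism. In a multiply connected domain there is one convex set for each end.
\item The minimal points are the extreme points. The non-minimal points fill the flat edges, along which the Martin kernel is affine.
\item Up to translation, every compact convex set occurs.
\end{enumerate}
The segments found in \cite{FKP} are thus the only form that non-minimality can take in the plane. There may be any finite or countable number of them, and the minimal boundary may be a Cantor set. To our knowledge, the convexity in (i) and statement (ii) are new even for the Laplacian in a general plane domain.

\medskip
Our main tool is the map which sends a point to the gradient of its Martin kernel at the base point. The idea of separating Martin points by this gradient goes back to Nadirashvili \cite{Na}. It rests on a count of nodal domains, as in the Rad\'o--Kneser--Choquet theorem. We prove a stronger rigidity property, which compares a Martin kernel with \emph{any} positive harmonic function attached to a single end. Since these functions form a convex set, both (i) and (ii) follow. For (iii) we reverse the construction: in the coordinates given by the gradient, the time-reversed process is a local martingale which avoids the convex set. The method uses no asymptotics of the Green's function. It also gives none, and it does not say along which Euclidean directions a given boundary point is reached.

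\medskip
\textbf{Detailed outline of the article.}
Sections~\ref{sub:process} and~\ref{sub:green} introduce the diffusion and its Martin kernel, and Section~\ref{sub:results} states the results. In Section~\ref{sec:rigidity} we prove the rigidity property. Results (i) and (ii) form Theorem~\ref{thm:main}, proved in Section~\ref{sec:main}. Result (iii) is Theorem~\ref{thm:converse}, proved in Section~\ref{sec:converse}. Section~\ref{sec:random} contains the application to random media, Theorem~\ref{thm:random}. In Section~\ref{sec:chains} we turn to random walks with bounded jumps, including reflected walks in the quadrant. Their paths can cross without meeting, so the nodal argument is not available, and Theorem~\ref{thm:chains} is proved by another method.

\subsection{Planar diffusions with measurable coefficients}\label{sub:process}

Let $D\subset\R^2$ be a connected open set. We consider the diffusion in $D$, killed at rate $c$ and upon leaving $D$, with generator
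\begin{equation}\label{eq:L}
\cL=\nabla\cdot(A\nabla)+b\cdot\nabla-c .
\end{equation}
The matrix $A$ need not be symmetric. A function is \emph{harmonic} if it is a continuous weak solution of $\cL h=0$.

\begin{hypothesis}[Coefficients and transience]\label{hyp:diff}
The coefficients are measurable and locally bounded in $D$, with $c\ge0$. The symmetric part of $A$ is locally uniformly positive definite. The coefficients are smooth in a neighbourhood of some point $o\in D$. Finally, $\cL$ is transient: the Dirichlet Green's functions of an exhaustion of $D$ increase to a limit $G(x,y)$ which is finite for $x\ne y$.
\end{hypothesis}

Our convention is $\cL G(\cdot,y)=-\delta_y$. Smoothness near $o$ allows us to take a gradient there. It holds in every piecewise smooth medium, whatever the number and shape of the interfaces.

\begin{rem}[Skew interfaces]\label{rem:skew}
The two-layer model of \cite{FKP} has covariances $\Sigma^\pm$, drifts $\mu^\pm$ and a skew vector $q\in\R\times(-1,1)$. In the two half-planes, put
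\[
A=\frac{\rho^\pm}{2}\Sigma^\pm+\theta^\pm\begin{pmatrix}0&-1\\1&0\end{pmatrix},\qquad b=\rho^\pm\mu^\pm,\qquad c=0,
\]
with $\rho^\pm>0$ and $\theta^\pm\in\R$ chosen so that the second row of $A$ is $(\pm q_1,1\pm q_2)$. Then $\cL h=0$ is the transmission problem of \cite{FKP}. So the form \eqref{eq:L} covers every $q$.
\end{rem}

\subsection{Green's function and Martin kernel}\label{sub:green}

For $y\in D\setminus\{o\}$, the Martin kernel is $K_y=G(\cdot,y)/G(o,y)$. The Martin compactification $\widehat D=D\cup\Gamma$ is compact and metrizable. A sequence $(y_n)$ leaving every compact subset of $D$ converges to a point $\xi\in\Gamma$ if and only if $K_{y_n}$ converges locally uniformly. The limit $K_\xi$ is a positive harmonic function which determines $\xi$, and we call it a \emph{Martin function}. The point $\xi$ is \emph{minimal} if every positive harmonic function below $K_\xi$ is proportional to $K_\xi$. The set of minimal points is $\Gamma_{\min}$.

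Let $\Sp^2=\R^2\cup\{\infty\}$. An \emph{end} of $D$ is a connected component $e$ of $\Sp^2\setminus D$, so a simply connected domain has one end. We write $y_n\to e$ if all accumulation points of $(y_n)$ in $\Sp^2$ lie in $e$. Let $\Gamma_e$ be the set of points of $\Gamma$ which are limits of such sequences. Then $\Gamma=\bigcup_e\Gamma_e$.

\begin{defi}[Gradient map]
The map $\Phi:\widehat D\to\Sp^2$ is defined by $\Phi(o)=\infty$ and
\[
\Phi(\xi)=\nabla K_\xi(o),\qquad \xi\ne o .
\]
In particular $\Phi(y)=\nabla_x\log G(x,y)|_{x=o}$ for $y\in D\setminus\{o\}$.
\end{defi}

For a compact convex set $\cC\subset\R^2$, we write $\ext\cC$ for its set of extreme points and $\partial\cC$ for its boundary in $\R^2$. Thus $\partial\cC=\cC$ when $\cC$ is a point or a segment. An \emph{edge} is a maximal non-trivial segment in $\partial\cC$. The endpoints of an edge are extreme, and every non-extreme point of $\partial\cC$ lies inside an edge.

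\subsection{Main results}\label{sub:results}

\subsubsection{Full and minimal Martin boundaries}

The first theorem is proved in Section~\ref{sec:main}.

\begin{theo}[Structure of the Martin boundary]\label{thm:main}
Under Hypothesis~\ref{hyp:diff}, $\Phi$ is a homeomorphism from $\widehat D$ onto a subset of $\Sp^2$. There are pairwise disjoint nonempty compact convex sets $\cC_e\subset\R^2$, indexed by the ends of $D$, with the following properties.
\begin{enumerate}[label=$(\roman*)$]
\item $\Phi(D)=\Sp^2\setminus\bigcup_e\cC_e$, and $\Phi(\Gamma_e)=\partial\cC_e$ for every $e$.
\item A point $\xi\in\Gamma_e$ is minimal if and only if $\Phi(\xi)\in\ext\cC_e$.
\item If $[\Phi(\alpha),\Phi(\beta)]$ is an edge of $\cC_e$ and $\Phi(\xi)=t\Phi(\alpha)+(1-t)\Phi(\beta)$ with $0<t<1$, then
\[
K_\xi=tK_\alpha+(1-t)K_\beta .
\]
\item If $D$ is simply connected, the unique convex set is
\begin{equation}\label{eq:C}
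\cC=\{\nabla h(o):\ h\text{ positive and harmonic in }D,\ h(o)=1\},
\end{equation}
and such an $h$ is a Martin function if and only if $\nabla h(o)\in\partial\cC$.
\end{enumerate}
\end{theo}

By $(iv)$, the full Martin boundary of a simply connected domain can be read from the positive harmonic functions alone.

For Brownian motion with covariance $\Sigma$ and drift $\mu\neq0$, the set $\cC$ is the filled ellipse $\{p:\frac12p\cdot\Sigma p+\mu\cdot p\le0\}$. For a general medium, $\partial\cC$ thus takes the place of the ellipse of the kernel method. In the model of \cite{FKP}, take $o$ off the interface. The minimal functions are exponential in the horizontal variable, and the exponent is the first coordinate of $\Phi$. Each of its two extreme values is taken by two minimal functions. Hence $\cC$ has two vertical edges, which are the two segments found there.

\subsubsection{Classification}

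The next theorem shows that there is no further restriction. When $c=0$, the constant function is harmonic, so the set \eqref{eq:C} must contain the origin.

\begin{theo}[Every convex set occurs]\label{thm:converse}
Let $\cC\subset\R^2$ be a compact convex set containing the origin. There is an operator \eqref{eq:L} on $\R^2$, with smooth coefficients and $c=0$, which satisfies Hypothesis~\ref{hyp:diff} and for which the set \eqref{eq:C} equals $\cC$.
\end{theo}

The extreme points of a planar compact convex set form a closed set, and every closed subset of the unit circle is the set of extreme points of its convex hull. The two theorems therefore give the following list.

\begin{corollary}[Classification]\label{cor:list}
Up to homeomorphism, the pairs $(\Gamma,\Gamma_{\min})$ arising in simply connected domains under Hypothesis~\ref{hyp:diff} are exactly:
\begin{itemize}
\item a single point, which is minimal;
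\item a segment and its two endpoints;
\item a circle and an arbitrary closed subset with at least three points.
\end{itemize}
The Martin compactification is a sphere in the first two cases and a closed disc in the third.
\end{corollary}

\subsubsection{Random media}

To show that $\Gamma$ is a circle, it now suffices to show that there are at least three minimal points. This gives a form of the Ney--Spitzer theorem for random planar media, proved in Section~\ref{sec:random}.

\begin{theo}[Stationary media]\label{thm:random}
Let $(A,b,c)$ be a random field on $\R^2$, stationary and ergodic under translations, with deterministic bounds and a deterministic ellipticity constant. Suppose that, almost surely, Hypothesis~\ref{hyp:diff} holds and
\begin{equation}\label{eq:decay}
\limsup_{|x|\to\infty}\frac1{|x|}\log\big(G(0,x)G(x,0)\big)\le-\kappa
\end{equation}
for some constant $\kappa>0$. Then the Martin boundary is almost surely a circle.
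\end{theo}

Condition \eqref{eq:decay} holds when $c$ is bounded below by a positive constant. It also holds when $A$ is constant and one coordinate of $b$ is bounded below by a positive constant. Indeed, conjugation by an exponential function reduces this case to the first one and leaves $G(0,x)G(x,0)$ unchanged.

\section{Harmonic functions and the rigidity property}\label{sec:rigidity}

\subsection{Classical facts}

We use four standard facts. For the first two, see \cite{St,HH} and \cite[Chapter~8]{GT}. The third is the local theory of equations with smooth coefficients \cite{Mi}. The fourth is the strong unique continuation theorem in dimension two \cite{Al}, which allows measurable non-symmetric coefficients.

\begin{enumerate}[label=(F\arabic*)]
\item\label{F1} Positive harmonic functions satisfy the local Harnack inequality and local H\"older estimates. The function $G$ is positive and continuous off the diagonal, and $G(x,y)\to\infty$ as $x\to y$.
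\item\label{F2} For an open set $\Omega\subset D$ and $x\in\Omega$, let $\pi^\Omega_x$ be the harmonic measure on $D\cap\partial\Omega$, that is, the possibly defective law of the exit point. If $s$ is a positive harmonic function in $D$ or a function $G(\cdot,y)$, then
\[
\int s\,d\pi^\Omega_x\le s(x).
\]
Equality holds if $s=G(\cdot,y)$ with $y\notin\overline\Omega$. It also holds if $s$ is harmonic and $\Omega$ is relatively compact in $D$.
\item\label{F3} Near $o$, harmonic functions are smooth, and their locally uniform convergence implies that of their gradients. As $y\to o$, $G(o,y)$ is of order $\log(1/|y-o|)$ and $|\nabla_xG(o,y)|$ is of order $1/|y-o|$.
\item\label{F4} A harmonic function on a connected open set which vanishes to infinite order at a point vanishes identically.
\end{enumerate}
By \ref{F1} and \ref{F3}, the map $\Phi$ is continuous on $\widehat D$.

\subsection{Preliminary lemmas}

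\begin{defi}[Functions with a single source]
For an end $e$, let $\cH_e$ be the set of positive harmonic functions $h$ in $D$ such that $h(o)=1$ and
\begin{equation}\label{eq:source}
h(x)=\int h\,d\pi_x^{\Omega\cap D},\qquad x\in\Omega\cap D,
\end{equation}
whenever $J\subset D$ is compact and $\Omega$ is a component of $\Sp^2\setminus J$ which does not contain $e$. For a point $\zeta\in D\setminus\{o\}$, let $\cH_\zeta=\{K_\zeta\}$. A \emph{source} is an end or a point of $D\setminus\{o\}$.
\end{defi}

The measure in \eqref{eq:source} is carried by $J$. By \ref{F2}, the identity also holds for $h=K_\zeta$ when $\zeta\notin\Omega\cup J$.

\begin{lemma}[Properties of $\cH_e$]\label{lem:He}
Let $e$ be an end.
\begin{enumerate}[label=$(\alph*)$]
\item The set $\cH_e$ is convex and contains $K_\xi$ for every $\xi\in\Gamma_e$.
\item Let $h_1,h_2$ be positive harmonic functions equal to $1$ at $o$, and let $0<t<1$. If $th_1+(1-t)h_2\in\cH_e$, then $h_1,h_2\in\cH_e$.
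\item If $D$ is simply connected, $\cH_e$ contains every positive harmonic function equal to $1$ at $o$.
\end{enumerate}
\end{lemma}

\begin{proof}
$(a)$ Convexity is clear. Let $y_n\to\xi$ with $y_n\to e$, and fix $J$ and $\Omega$. For large $n$, the point $y_n$ lies in the component of $\Sp^2\setminus J$ containing $e$, so $K_{y_n}$ satisfies \eqref{eq:source}. The identity passes to the limit because the convergence is uniform on $J$.

$(b)$ Both functions satisfy the inequality in \ref{F2}. Since their combination satisfies the equality, so does each of them.

$(c)$ Here $e=\Sp^2\setminus D$, so $\overline\Omega\subset\Omega\cup J\subset D$. Thus $\Omega$ is relatively compact in $D$, and \ref{F2} applies.
\end{proof}

\begin{lemma}[Level sets of a quotient]\label{lem:level}
Let $\sigma$ be a source, $h\in\cH_\sigma$, and $y\in D\setminus\{o\}$ with $y\ne\sigma$. Put $r=K_y/h$ and let $\lambda>0$.
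\begin{enumerate}[label=$(\alph*)$]
\item The open set $\{r>\lambda\}$ is connected.
\item If $J$ is a compact subset of $\{r>\lambda\}$, then $\{r<\lambda\}$ lies in a single component of $\Sp^2\setminus J$.
\end{enumerate}
\end{lemma}

\begin{proof}
The function $r:D\to[0,\infty]$ is continuous. We have $r(y)=\infty$, and $r(\sigma)=0$ if $\sigma$ is a point of $D$.

$(a)$ Suppose that a component $\Omega$ of $\{r>\lambda\}$ does not contain $y$. Then $y\notin\overline\Omega$, and $r=\lambda$ on $D\cap\partial\Omega$. For $x\in\Omega$, \ref{F2} gives
\[
K_y(x)=\int K_y\,d\pi_x^\Omega=\lambda\int h\,d\pi_x^\Omega\le\lambda h(x),
\]
a contradiction.

$(b)$ The source does not meet $J$, so it lies in one component of $\Sp^2\setminus J$. Let $\Omega$ be any other component. For $x\in\Omega\cap D$, \eqref{eq:source} and \ref{F2} give
\[
\lambda h(x)=\int\lambda h\,d\pi_x^{\Omega\cap D}\le\int K_y\,d\pi_x^{\Omega\cap D}\le K_y(x).
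\]
Hence $\{r<\lambda\}$ lies in the component of $\sigma$.
\end{proof}

\subsection{The rigidity property}

\begin{proposition}[Rigidity]\label{prop:rigid}
Let $\xi\in\widehat D\setminus\{o\}$, let $\sigma$ be a source and let $h\in\cH_\sigma$. If $\nabla K_\xi(o)=\nabla h(o)$, then $K_\xi=h$.
\end{proposition}

\begin{proof}
Suppose that $u=K_\xi-h$ is not identically zero. In particular $\xi\neq\sigma$.

\textbf{Step 1: a saddle at $o$.} The function $u$ is harmonic in $D$ minus at most two points, which is connected. Both $u$ and $\nabla u$ vanish at $o$. By \ref{F4}, the Taylor expansion of $u$ at $o$ has a first nonzero homogeneous term $Q$, of degree $m\ge2$. The terms of lowest degree in $\cL u=0$ give $\sum A_{ij}(o)\partial_i\partial_jQ=0$. After a linear change of variables, $Q$ is therefore the real part of a nonzero multiple of $(x_1+ix_2)^m$. Its sign alternates on $2m\ge4$ sectors.

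We can thus find four short segments $[o,p_1]$, $[o,q_1]$, $[o,p_2]$, $[o,q_2]$, in this cyclic order around $o$ and avoiding the poles, such that $u>0$ on $(o,p_i]$ and $u<0$ on $(o,q_i]$. Put
\[
I_+=[p_1,o]\cup[o,p_2],\qquad I_-=[q_1,o]\cup[o,q_2].
\]
Choose $\eps>0$ such that $K_\xi/h>1+2\eps$ at $p_1,p_2$ and $K_\xi/h<1-2\eps$ at $q_1,q_2$.

\textbf{Step 2: approximation of $\xi$.} Choose $y\in D\setminus\{o\}$, $y\ne\sigma$, such that $r=K_y/h$ satisfies $|r-K_\xi/h|<\eps$ on $I_+\cup I_-$. If $\xi\in D$, take $y=\xi$. Then
\begin{equation}\label{eq:signs}
r>1-\eps\ \text{ on }I_+,\qquad r<1+\eps\ \text{ on }I_-,\qquad r(p_i)>1+\eps,\qquad r(q_i)<1-\eps .
\end{equation}

\textbf{Step 3: a separating loop.} By Lemma~\ref{lem:level}$(a)$, there is a path from $p_2$ to $p_1$ in $\{r>1+\eps\}$. By \eqref{eq:signs}, it avoids $I_-$. Together with $I_+$, it forms a closed curve $J\subset\{r>1-\eps\}$. This curve meets $I_-$ only once, at $o$, and crosses it there. The winding numbers of $J$ around $q_1$ and $q_2$ therefore differ by one, so these points lie in different components of $\Sp^2\setminus J$. Both belong to $\{r<1-\eps\}$, which contradicts Lemma~\ref{lem:level}$(b)$.
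\end{proof}

\section{Proof of Theorem~\ref{thm:main}: full and minimal Martin boundaries}\label{sec:main}

\textbf{Step 1: $\Phi$ is an embedding.} By Lemma~\ref{lem:He}$(a)$, every kernel $K_\xi$ with $\xi\in\widehat D\setminus\{o\}$ belongs to some $\cH_\sigma$. Distinct points have distinct kernels, so Proposition~\ref{prop:rigid} shows that $\Phi$ is injective. As $\widehat D$ is compact, $\Phi$ is a homeomorphism onto its image. By invariance of domain, $D'=\Phi(D)$ is a connected open subset of $\Sp^2$. It contains $\infty$.

\medskip
\textbf{Step 2: the complementary components are convex.} The components of the complement of a domain in $\Sp^2$ correspond to its topological ends. So the homeomorphism $\Phi:D\to D'$ induces a bijection $e\mapsto e'$ from the ends of $D$ to the components of $\Sp^2\setminus D'$, such that $y_n\to e$ if and only if $\Phi(y_n)\to e'$.

We have $\partial e'=e'\cap\overline{D'}$, because a disc which meets $e'$ and avoids $D'$ is contained in $e'$. By the continuity of $\Phi$ and the compactness of $\widehat D$, it follows that
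\begin{equation}\label{eq:bd}
\Phi(\Gamma_e)=\partial e'.
\end{equation}
Define
\[
\cC_e=\{\nabla h(o):h\in\cH_e\}.
\]
By Lemma~\ref{lem:He}$(a)$ and \eqref{eq:bd}, this set is convex and contains $\partial e'$. It does not meet $D'$. Otherwise Proposition~\ref{prop:rigid} would give $K_y=h$ for some $y\in D\setminus\{o\}$ and $h\in\cH_e$, whereas $K_y$ has a pole.

Thus $\cC_e$ is a connected subset of $\Sp^2\setminus D'$ which meets $e'$, and so $\cC_e\subset e'$. On the other hand $e'$ is a compact subset of $\R^2$, so
\[
e'\subset\conv(\partial e')\subset\cC_e .
\]
Hence $\cC_e=e'$. The sets $\cC_e$ are therefore compact and disjoint, and $(i)$ holds.

\medskip
\textbf{Step 3: minimal points.} By $(i)$ and Proposition~\ref{prop:rigid},
\begin{equation}\label{eq:unique}
\text{if }h\in\cH_e\text{ and }\nabla h(o)\in\partial\cC_e,\text{ then }h=K_\xi\text{ with }\xi=\Phi^{-1}(\nabla h(o)).
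\end{equation}
Together with Lemma~\ref{lem:He}$(c)$, this proves $(iv)$. Applied to $h=tK_\alpha+(1-t)K_\beta$, it proves $(iii)$. In particular, $\xi$ is not minimal when $\Phi(\xi)$ is not extreme.

Conversely, let $\Phi(\xi)\in\ext\cC_e$. Suppose that $K_\xi=th_1+(1-t)h_2$, where $0<t<1$ and $h_1,h_2$ are positive harmonic functions equal to $1$ at $o$. By Lemma~\ref{lem:He}$(b)$, both belong to $\cH_e$. Their gradients at $o$ lie in $\cC_e$ and average to an extreme point, so both equal $\Phi(\xi)$. By \eqref{eq:unique}, $h_1=h_2=K_\xi$. Hence $\xi$ is minimal, which proves $(ii)$. \qed

\section{Proof of Theorem~\ref{thm:converse}: a medium with a prescribed convex set}\label{sec:converse}

We construct the diffusion on the complement of $\cC$, in such a way that $\Phi$ is the identity. The coordinates of $\Phi$ are quotients of solutions of the adjoint equation, so we build the adjoint operator first.

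\subsection{Construction of the adjoint operator}

Let $Y=\R^2\setminus\cC$, with coordinate $p$.

\begin{lemma}[Barrier function]\label{lem:V}
There is a smooth function $\delta\ge0$ on $\R^2$, vanishing exactly on $\cC$ and tending to infinity at infinity, such that the Hessian of $V=-\log\delta$ has a negative eigenvalue at every point of $Y$.
\end{lemma}

\begin{proof}
Let $H(\theta)=\max_{p\in\cC}p\cdot\theta$. Let $\psi$ be a smooth function which vanishes on $(-\infty,0]$ and satisfies $\psi''>0$ on $(0,\infty)$. Put
\[
\delta(p)=\int_{\Sp^1}\psi\big(p\cdot\theta-H(\theta)\big)\,d\theta .
\]
This function vanishes on $\cC$ and tends to infinity at infinity. If $p\in Y$, then $p\cdot\theta>H(\theta)$ on a nonempty open set of directions. Hence $\delta(p)>0$ and $\nabla^2\delta(p)$ is positive definite. For a unit vector $\tau$ orthogonal to $\nabla\delta(p)$, we get $\nabla^2V(\tau,\tau)=-\nabla^2\delta(\tau,\tau)/\delta<0$.
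\end{proof}

Put $N=\{0<\delta\le1\}$. For large $R$, the set $\cC\cup N$ lies in $\{|p|<R\}$, and
\begin{equation}\label{eq:chart}
p=\frac{z}{|z|^2\log(1/|z|)}
\end{equation}
is a diffeomorphism from a small punctured disc in the $z$-plane onto $\{|p|>R\}$. We add to $Y$ a point $o$ corresponding to $z=0$, and use $z$ as a chart around it. The resulting smooth surface $D$ is homeomorphic to $\Sp^2\setminus\cC$, hence diffeomorphic to $\R^2$. We identify $D$ with $\R^2$ by a diffeomorphism whose differential at $o$, in the chart $z$, is the identity.

Let $g$ be a smooth positive function on $Y$, equal to $\log(1/|z|)$ for $|p|>2R$. In this region $g$ and $gp_i=z_i/|z|^2$ are harmonic for the Laplacian $\Delta_z$. The elliptic operator $f\mapsto g^{-1}\Delta_z(gf)$ therefore annihilates $1$, $p_1$ and $p_2$. In the coordinate $p$, it has the form $\sum a^0_{ij}\partial_i\partial_j$.

Choose a smooth field $a$ of positive definite symmetric matrices on $Y$ such that
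\[
a=a^0\ \text{ for }|p|\ge3R,\qquad MV<0\ \text{ on }N,\qquad\text{where }M=\sum a_{ij}\partial_i\partial_j .
\]
This is possible locally by Lemma~\ref{lem:V}. The conditions on $a$ are convex, so a partition of unity gives a global choice. Define
\[
L^*w=g\,M(w/g).
\]
Near $o$ this operator equals $\Delta_z$, so it extends to a smooth elliptic operator on $D$. By construction, $L^*g=0$ and $L^*(gp_i)=0$ on $Y$.

\begin{lemma}[Liouville property]\label{lem:liouville}
If $L^*w=0$ on $D$ and $w/g$ is bounded on $Y$, then $w=0$.
\end{lemma}

\begin{proof}
The bounded function $f=w/g$ satisfies $Mf=0$. It tends to $0$ as $|p|\to\infty$, since $g\to\infty$ at $o$. For $\eps>0$, we have $M(f-\eps V)>0$ on $N$, and $f-\eps V\to-\infty$ at $\cC$. So the maximum of $f-\eps V$ over $N$ is attained on $\{\delta=1\}$. Letting $\eps\to0$ gives $f\le\max_{\{\delta=1\}}f$ on $N$.

If $\sup f>0$, the supremum is therefore attained in $Y$. By the strong maximum principle $f$ is then a positive constant, which contradicts its limit at infinity. Hence $f\le0$, and the same argument applies to $-f$.
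\end{proof}

\subsection{Computation of the gradient map}

Fix a smooth area measure on $D$ equal to $dz$ near $o$, and let $L$ be the formal adjoint of $L^*$. Then $L=\Delta_z$ near $o$.

Since $L^*g=-2\pi\delta_o$, the operator $L^*$ has a positive supersolution which is not a solution. By criticality theory \cite[Chapter~4]{Pi}, $L$ and $L^*$ then have minimal positive Green's functions, which are transposes of each other. Write $G$ for that of $L$. By minimality, $2\pi G(o,\cdot)\le g$. Lemma~\ref{lem:liouville}, applied to the difference, gives
\begin{equation}\label{eq:Gg}
2\pi G(o,\cdot)=g .
\end{equation}

Next consider $w_i=gp_i-2\pi\,\partial_{x_i}G(o,\cdot)$, which solves $L^*w_i=0$ on $Y$. In the chart around $o$, the function $2\pi G(x,z)+\log|x-z|$ is smooth and harmonic in each variable. Moreover,
\[
-\partial_{x_i}\log|x-z|\,\big|_{x=0}=z_i/|z|^2=gp_i .
\]
So $w_i$ extends to a solution on $D$. Outside a neighbourhood of $o$, the coordinate $p$ is bounded, and Harnack's inequality in $x$ gives $|\nabla_xG(o,y)|\le C\,G(o,y)$. Hence $w_i/g$ is bounded, and $w_i=0$ by Lemma~\ref{lem:liouville}. With \eqref{eq:Gg}, this gives
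\begin{equation}\label{eq:identity}
\nabla_x\log G(x,y)|_{x=o}=p(y),\qquad y\in Y .
\end{equation}

It remains to remove the zero-order term of $L$. Let $p(y)$ tend to a point of $\partial\cC$ in \eqref{eq:identity}. By Harnack's inequality, this point is the gradient at $o$ of a positive solution of $Lh=0$ with $h(o)=1$. Since $0\in\cC=\conv(\partial\cC)$, some convex combination $h_0$ of these solutions satisfies $\nabla h_0(o)=0$.

The operator $\cL u=h_0^{-1}L(h_0u)$ is smooth and elliptic, and it annihilates constants. It has the form \eqref{eq:L} with $c=0$. Its Green's function is $G(x,y)/h_0(x)$ times a positive function of $y$. By \eqref{eq:identity}, its gradient map is $\Phi=p$, so $\Phi(D)=\Sp^2\setminus\cC$. By Theorem~\ref{thm:main}, its convex set is $\cC$. \qed

\section{Proof of Theorem~\ref{thm:random}: random media}\label{sec:random}

We average Martin kernels along a line, as Hoffman \cite{Ho} does with Busemann functions in first-passage percolation.

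The limits of $G(\cdot,y)/G(0,y)$ as $y\to\infty$ form a random compact set of functions. By Theorem~\ref{thm:main}, if $\Gamma$ is not a circle, this set is a point or a line segment. This event is translation invariant. Suppose that it has probability one.

\medskip
\textbf{Step 1: a direction of equal growth.} Let $h_1,h_2$ be the endpoints of the segment, numbered by an independent fair coin, with $h_1=h_2$ in the case of a point. Put $F_i=\log h_i$ and $F=F_1-F_2$. The pair $(F_1,F_2)$ vanishes at $0$ and has stationary increments. By Harnack's inequality, $|F_i(x)-F_i(x')|\le C(1+|x-x'|)$ with a deterministic $C$.

For $v\in\R^2$, the ergodic theorem shows that $F(\ell v)/\ell$ converges almost surely and in $L^1$ as $\ell\to\infty$. A fixed translation changes $F(\ell v)$ by a bounded amount, so the limit is invariant under all translations. It is therefore the conditional expectation of $F(v)$ given the invariant $\sigma$-field. This is additive and locally bounded in $v$, so it equals $W\cdot v$ for a random vector $W$.

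The unordered pair $\{W,-W\}$ is a translation invariant function of the coefficients, so it is deterministic. We can thus fix a deterministic unit vector $v$ orthogonal to $W$, and
\begin{equation}\label{eq:sublinear}
\E|F(\ell v)|=o(\ell).
\end{equation}

\textbf{Step 2: comparison with the Green's function.} Fix $\ell\ge2$, put $z=\ell v$, and define
\[
T_n=\log\frac{G((n-1)z,nz)}{G(0,nz)}+\log\frac{G(z,0)}{G(nz,0)} .
\]
Write both logarithms as telescoping sums over the points $kz$. By Harnack's inequality, the summands are bounded by a deterministic constant depending on $\ell$. By stationarity,
\[
\E T_n=\sum_{j=2}^n\left(\E\log\frac{G(z,jz)}{G(0,jz)}+\E\log\frac{G(-z,-jz)}{G(0,-jz)}\right).
\]
As $j\to\infty$, every limit of $G(\cdot,\pm jz)/G(0,\pm jz)$ is a convex combination of $h_1$ and $h_2$. Fatou's lemma gives
\[
\limsup_{n\to\infty}\frac{\E T_n}{n}\le\E\max_iF_i(z)+\E\max_iF_i(-z)=\E|F(z)| .
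\]
The equality holds because $(F_i(-z))_i$ and $(-F_i(z))_i$ have the same law.

On the other hand, $T_n+\log\big(G(0,nz)G(nz,0)\big)$ is tight by stationarity. Since $T_n/n$ is bounded, \eqref{eq:decay} gives $\liminf\E T_n/n\ge\kappa\ell$. Thus $\E|F(\ell v)|\ge\kappa\ell$ for all $\ell\geq2$, which contradicts \eqref{eq:sublinear}. By ergodicity, $\Gamma$ is almost surely a circle. \qed

\section{Generalization to random walks with bounded jumps}\label{sec:chains}

In this section we use trajectories of conditioned walks as barriers. Random walk paths are used in this way for the Poisson boundary in \cite{Ge,HP}. Here each barrier converges to a prescribed minimal point, which gives control of all the Martin points.

\subsection{Hypotheses and statement}

Let $\sG$ be an infinite, connected, locally finite planar graph, with vertex set $X$, graph distance $d$ and a base vertex $o$. Let $P=(p(x,y))$ be an irreducible substochastic matrix on $X$ with finite Green's function $G=\sum_nP^n$.

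\begin{hypothesis}[Jumps]\label{hyp:chain}
One of the following conditions holds.
\begin{enumerate}[label=$(\alph*)$]
\item There are $R\geq1$ and $\eps>0$ such that $p(x,y)=0$ when $d(x,y)>R$, and $\sup_np^{(n)}(x,y)\ge\eps$ when $d(x,y)=1$.
\item We have $p(x,y)=0$ when $d(x,y)>1$. In this case we put $R=0$.
\end{enumerate}
\end{hypothesis}

Condition $(a)$ covers uniformly irreducible walks with bounded jumps in $\Z^2$, in a half-plane or in a quadrant. The transition probabilities may depend arbitrarily on the site, with reflection or killing. It also covers walks modulated by a finite set, whose extra states can be attached to the sites as leaves. Condition $(b)$ requires no uniformity.

We define $K_y$, $\Gamma$ and $\Gamma_{\min}$ as before, and closures are taken in $X\cup\Gamma$. For an end $e$ of the graph, $\Gamma_e$ is the set of Martin limits of sequences converging to $e$.

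\begin{theo}[Martin boundary of planar random walks]\label{thm:chains}
Assume Hypothesis~\ref{hyp:chain}. For every end $e$, there are a compact convex set $\cC_e\subset\R^2$ and a homeomorphism $\Psi$ from $\Gamma_e$ onto a compact set, with
\[
\ext\cC_e\subset\Psi(\Gamma_e)\subset\partial\cC_e ,
\]
such that statements $(ii)$ and $(iii)$ of Theorem~\ref{thm:main} hold with $\Psi$ in place of $\Phi$. In particular, every non-minimal Martin function is a convex combination of exactly two minimal ones. If $\sG$ has one end, then $\Gamma$ is homeomorphic to a closed subset of the circle, and $\Gamma_{\min}$ is closed.
\end{theo}

Unlike in Theorem~\ref{thm:main}, the edges need not be filled, as the countable boundaries of \cite{IKR} show.

\subsection{Barriers}

We recall the following from Martin's theory \cite{Dy,Wo}. Since each row of $P$ has finite support, $K_\xi$ is harmonic for every $\xi\in\Gamma$. Every positive harmonic function $h$ can be written $h=\int K_\eta\,\nu_h(d\eta)$ for a unique measure $\nu_h$ carried by $\Gamma_{\min}$. The $h$-process, with transitions $p(x,y)h(y)/h(x)$ and started at $o$, converges almost surely to a point of law $\nu_h/h(o)$. We write $\nu_\xi$ for $\nu_{K_\xi}$.

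\begin{lemma}[Rays]\label{lem:rays}
Let $\eta\in\Gamma_{\min}$. If $y_n\to\eta$ and $d(y_n,y_n')\le R$, then $y_n'\to\eta$. Moreover, some infinite self-avoiding path $\gamma_\eta$ of $\sG$ converges to $\eta$.
\end{lemma}

\begin{proof}
The first statement is trivial in case $(b)$. In case $(a)$, the inequality $G(x,y)p^{(n)}(y,y')\le G(x,y')$ gives $\eps G(\cdot,y)\le G(\cdot,y')$ for neighbours $y,y'$. Hence $K_{y_n'}\le\eps^{-2R}K_{y_n}$. By minimality, every limit of $K_{y_n'}$ equals $K_\eta$.

Now take a trajectory of the $K_\eta$-process which converges to $\eta$, and join its consecutive positions by shortest paths. The resulting path of $\sG$ still converges to $\eta$, so it visits each vertex finitely often. Erasing its loops gives $\gamma_\eta$.
\end{proof}

\begin{lemma}[Barrier lemma]\label{lem:barrier}
Let $U,B\subset X$ be such that every path of $\sG$ from $X\setminus U$ to $U$ meets $B$. Suppose that $Z=\overline B\cap\Gamma$ is a finite set of minimal points, and let $\xi\in\overline U\cap\Gamma$. Then $\nu_\xi$ is carried by $\overline U\cup Z$. If $\nu_\xi(Z)=0$, the $K_\xi$-process almost surely stays in $U$ from some time on.
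\end{lemma}

\begin{proof}
Let $B'$ consist of $o$ and the vertices within distance $R$ of $B$. Every trajectory of the chain from $X\setminus U$ to $U$ visits $B'$. By Lemma~\ref{lem:rays}, $\overline{B'}\cap\Gamma=Z$.

For $y\in U$, let $s_y(x)$ be the total weight of the trajectories from $x$ to $y$ which visit $B'$, divided by $G(o,y)$. Then $s_y\le K_y$, with equality on $X\setminus U$ and at $o$. Decomposing at the last visit to $B'$ gives
\[
s_y=\sum_{w\in B'}m_y(w)K_w
\]
with weights $m_y(w)\ge0$. Evaluating at $o$ shows that $m_y$ is a probability measure.

Let $y\to\xi$ in $U$, along a subsequence on which $m_y$ converges weakly to a measure $m$ on the compact set $B'\cup Z$. Put
\[
u=\sum_{w\in B'}m(w)K_w,\qquad h=K_\xi-\sum_{\eta\in Z}m(\eta)K_\eta .
\]
Since $w\mapsto K_w(x)$ is continuous, we get $0\le u\le h$, with $u=h$ on $X\setminus U$. The function $h$ is harmonic, so it is either zero or positive, and $\nu_\xi=\nu_h+\sum_{\eta\in Z}m(\eta)\delta_\eta$.

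Suppose that $h>0$. The function $u$ is a finite potential, so $P^nu\to0$. Along the $h$-process, $u/h$ is therefore a nonnegative supermartingale whose mean tends to $0$, and it tends to $0$ almost surely. Since $u/h=1$ outside $U$, the $h$-process eventually stays in $U$, and $\nu_h$ is carried by $\overline U$. This proves the first statement. If $\nu_\xi(Z)=0$, then $h=K_\xi$, which gives the second.
\end{proof}

Apply the lemma to a finite set $B$ and a component $U$ of $\sG\setminus B$. It shows that a point $\xi\in\Gamma$ lies in the closure of only one such component, and that this closure carries $\nu_\xi$. We recover some known facts (compare \cite{PW}): $\Gamma_e$ is compact, every sequence converging to a point $\xi\in\Gamma_e$ converges to $e$, and $\nu_\xi(\Gamma_e)=1$.

\subsection{The cyclic order}

Fix an end $e$ and put $E=\Gamma_e\cap\Gamma_{\min}$. Richter and Thomassen \cite{RT} proved that the end compactification of a $2$-connected locally finite planar graph embeds in $\Sp^2$. The same then holds for $\sG$. Indeed, doubling each edge and drawing a small cycle around each vertex makes $\sG$ $2$-connected without changing its ends.

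Fix such an embedding, with $e$ at $\infty$. The rays $\gamma_\eta$, $\eta\in E$, are then simple curves tending to infinity in the plane. Any two are eventually disjoint, since they have different Martin limits. Their counterclockwise order at infinity is a total cyclic order on $E$. For $\alpha\ne\beta$, we write $(\alpha,\beta)$ and $[\alpha,\beta]$ for the open and closed arcs of $E$ from $\alpha$ to $\beta$.

Join tails of $\gamma_\alpha$ and $\gamma_\beta$ into a doubly infinite self-avoiding path $\gamma$. Together with $\infty$, it is a Jordan curve. Let $U_{\alpha\beta}$ be the set of vertices in the closed region which it bounds counterclockwise from $\gamma_\alpha$ to $\gamma_\beta$. Let $U_{\beta\alpha}$ be the set of vertices in the other closed region. Put
\[
S_{\alpha\beta}=\overline{U_{\alpha\beta}}\cap\Gamma_e .
\]
Outside a bounded part of the plane, $U_{\alpha\beta}$ does not depend on how the tails are joined, and it equals $U_{\alpha\eta}\cup U_{\eta\beta}$ when $\eta\in(\alpha,\beta)$. Bounded sets do not accumulate on $\Gamma_e$. The closed sets $S_{\alpha\beta}$ are therefore well defined, and
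\begin{equation}\label{eq:cover}
\Gamma_e=S_{\alpha\beta}\cup S_{\beta\alpha},\qquad S_{\alpha\beta}=S_{\alpha\eta}\cup S_{\eta\beta}\quad\text{for }\eta\in(\alpha,\beta).
\end{equation}

\begin{lemma}[Sectors]\label{lem:sector}
We have $S_{\alpha\beta}\cap E=[\alpha,\beta]$. For every $\xi\in S_{\alpha\beta}$, the measure $\nu_\xi$ is carried by $[\alpha,\beta]$.
\end{lemma}

\begin{proof}
If $\eta\in[\alpha,\beta]$, a tail of $\gamma_\eta$ lies in $U_{\alpha\beta}$, so $\eta\in S_{\alpha\beta}$. Suppose now that some $\eta\in(\beta,\alpha)$ belongs to $S_{\alpha\beta}$. It also belongs to $S_{\beta\alpha}$. Apply Lemma~\ref{lem:barrier} to both regions, with $B=\gamma$ and $Z=\{\alpha,\beta\}$. The $K_\eta$-process eventually stays in $U_{\alpha\beta}\cap U_{\beta\alpha}=\gamma$. This is impossible, since it converges to $\eta\notin Z$. The second statement follows from the first, Lemma~\ref{lem:barrier} and $\nu_\xi(E)=1$.
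\end{proof}

\subsection{Proof of Theorem~\ref{thm:chains}}

Let $\xi\in\Gamma_e$.

\medskip
\textbf{Step 1: at most two minimal functions.} Suppose that the support of $\nu_\xi$ contains three points $\alpha,\beta,\eta$ of $E$, in this cyclic order. By \eqref{eq:cover}, $\xi$ belongs to one of $S_{\alpha\beta}$, $S_{\beta\eta}$, $S_{\eta\alpha}$, say the first. By Lemma~\ref{lem:sector}, this closed set carries $\nu_\xi$ and does not contain $\eta$, a contradiction. Hence, if $\xi$ is not minimal,
\[
\nu_\xi=t\delta_\alpha+(1-t)\delta_\beta,\qquad \alpha\ne\beta,\quad 0<t<1 .
\]

\textbf{Step 2: the two points are adjacent.} For such a point, we claim that
\begin{equation}\label{eq:gap}
\xi\in S_{\alpha\beta}\ \Longrightarrow\ (\alpha,\beta)=\emptyset,
\end{equation}
and likewise with $\alpha$ and $\beta$ exchanged. Indeed, if $\eta\in(\alpha,\beta)$, then \eqref{eq:cover} and Lemma~\ref{lem:sector} show that $\nu_\xi$ is carried by $[\alpha,\eta]$ or by $[\eta,\beta]$. Neither arc contains both $\alpha$ and $\beta$. This proves \eqref{eq:gap}. By \eqref{eq:cover}, one of the two open arcs between $\alpha$ and $\beta$ is empty.

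\medskip
\textbf{Step 3: $E$ is compact.} Suppose that points $\eta_n\in E$ converge to a non-minimal point $\xi$ as above. After exchanging $\alpha$ and $\beta$ if necessary, infinitely many $\eta_n$ lie in $(\alpha,\beta)\subset S_{\alpha\beta}$. Then $\xi\in S_{\alpha\beta}$, which contradicts \eqref{eq:gap}.

\medskip
\textbf{Step 4: the convex set.} By Lemma~\ref{lem:sector}, the closed arcs of $E$ are closed sets. Lemma~\ref{lem:cyclic} then gives an order-preserving embedding $\iota$ of $E$ into the unit circle. Put
\[
\cC_e=\conv\iota(E),\qquad\Psi(\xi)=\int\iota\,d\nu_\xi ,
\]
so that $\ext\cC_e=\iota(E)=\Psi(E)$. The map $\nu\mapsto\int K_\eta\,\nu(d\eta)$ is continuous and injective on the compact set of probability measures on $E$. Its inverse is therefore continuous, and so is $\Psi$.

By Steps 1 and 2, a non-minimal point with kernel $tK_\alpha+(1-t)K_\beta$ is sent to $t\iota(\alpha)+(1-t)\iota(\beta)$, and $[\iota(\alpha),\iota(\beta)]$ is an edge of $\cC_e$. A point inside an edge determines that edge and the weights of its endpoints. Hence $\Psi$ is injective, takes its values in $\partial\cC_e$, and satisfies $(ii)$ and $(iii)$. Since $\Gamma_e$ is compact, $\Psi$ is a homeomorphism onto its image. \qed

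\appendix

\section{A lemma on cyclic orders}

The following variant of Cantor's theorem on dense orders is included for completeness.

\begin{lemma}\label{lem:cyclic}
Let $E$ be a compact metrizable space with a total cyclic order whose closed arcs are closed sets. Then there is an order-preserving homeomorphism from $E$ onto a subset of $\Sp^1$.
\end{lemma}

\begin{proof}
We may assume that $E$ is infinite. Call an ordered pair of distinct points $\alpha,\beta$ a gap if $(\alpha,\beta)=\emptyset$. There are at most countably many gaps. Indeed, given one gap $\alpha_0,\beta_0$, any other gap $\alpha,\beta$ splits $E$ into the disjoint closed arcs $[\beta_0,\alpha]$ and $[\beta,\alpha_0]$, possibly reduced to points. Distinct gaps give distinct splittings, and a compact metrizable space has only countably many clopen subsets.

Insert a copy of $(0,1)$ in each gap, and call the resulting cyclically ordered set $E'$. Let $Q$ consist of a countable dense subset of $E$ and the rational points of the inserted intervals. Since the open arcs of $E$ are open sets, $Q$ meets every open arc of $E'$. By Cantor's theorem, $Q$ is order-isomorphic to the set of roots of unity. The isomorphism extends by cuts to an order-preserving injection $\iota:E'\to\Sp^1$.

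The open arcs with endpoints in $\iota(Q)$ form a basis of $\Sp^1$. The preimage in $E$ of the complement of such an arc is empty, a point or a closed arc, hence closed. So $\iota$ is continuous on $E$, and it is an embedding because $E$ is compact.
\end{proof}

\end{document}
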